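\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theor}{Theorem}
\newtheorem{propo}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corol}{Corollary}
\newtheorem{defin}{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\dd}{\,\mathrm{d}}

\title{Lanford's theorem with specular reflection over long times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive the Boltzmann equation from $N$ hard spheres reflected specularly by a wall, on every time interval on which the Boltzmann solution keeps a Gaussian bound. The result covers the half-space in dimensions two and three. In dimension three it also covers every uniformly convex $C^3$ container and the exterior of every convex $C^2$ obstacle. All marginals converge in $L^1$. The proof controls the recollisions without translation invariance, in the presence of double collisions at the wall and of focusing by the wall.
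\end{abstract}

\tableofcontents

\section{Introduction}

The Boltzmann equation is meant to describe a dilute gas over many mean free times, and a gas is usually confined by walls. Rigorous derivations have so far handled one of these two features at a time. Lanford \cite{Lan} obtained the equation from hard spheres on a fraction of the mean free time (see also \cite{CIP,GST}). On that time scale, Dolmaire \cite{Dol} treated the half-space with specular reflection, and Le Bihan \cite{LB} a slab with random reflection. Deng, Hani and Ma removed the time restriction in the whole space \cite{DHM} and on the torus \cite{DHM2} (see \cite{Hua} for $d\ge4$). Their theorem was extended to short-range potentials in \cite{OAI,DJW}. These long time results all concern domains without boundary. We prove one with a wall.

Let $\Omega\subset\R^d$ be a half-space or a domain with compact $C^2$ boundary. We consider $N$ spheres of diameter $\eps$, with $N\eps^{d-1}=1$. They collide elastically, and their centres are reflected specularly on $\partial\Omega$. For the half-space this is the model of \cite{Dol}, up to a translation by $\eps/2$. The initial law is $f_0^{\otimes N}$ conditioned on the absence of overlap, and $f_N^{(k)}(t)$ is the $k$-th marginal at time $t$. The expected limit is
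\begin{equation}\label{Boltz}
\partial_tf+v\cdot\nabla_xf=\int_{\mathbb S^{d-1}\times\R^d}[\omega\cdot(v_*-v)]_+\,(f'f'_*-ff_*)\dd\omega\dd v_*,
\end{equation}
with specular reflection on $\partial\Omega$.

A one-particle trajectory is \emph{regular} on a time interval if its speed is not zero and it meets the wall finitely many times, always transversally. Our assumption on the domain is the following.
\begin{itemize}
\item[(H)] For every $x\in\overline\Omega$ and almost every $v$, the trajectory issued from $(x,v)$ is regular on every bounded interval.
\end{itemize}
It holds if $\R^d\setminus\Omega$ is convex: there is at most one reflection, and the tangent directions bound a convex cone. It also holds if $\Omega$ is bounded, $C^3$ and uniformly convex, by the velocity lemma of \cite{Guo}.

\begin{theor}[Long time Lanford theorem with specular reflection]\label{main}
Assume that $d=3$ and (H) holds, or that $\Omega$ is a half-plane. Let $f_0$ be a continuous probability density on $\overline\Omega\times\R^d$ satisfying the specular condition. Let $T>0$ be arbitrary. Assume that \eqref{Boltz} has a mild solution $f$ on $[0,T]$ with datum $f_0$ and that, for some $A,\beta>0$,
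$$|f(t,x,v)|\le A\,\langle x\rangle^{-d-1}e^{-\beta|v|^2},\qquad 0\le t\le T .$$
Then, for every $k\ge1$,
$$\sup_{0\le t\le T}\big\|f_N^{(k)}(t)-f(t)^{\otimes k}\big\|_{L^1}\longrightarrow0\qquad\text{as }N\to\infty .$$
\end{theor}

There is no smallness condition. In a convex container, the global solutions of Kim and Lee \cite{KL} give examples for every $T$. We do not reach arbitrary smooth domains, curved planar domains or dimensions $d\ge4$. Unlike \cite{Dol}, we obtain neither a rate nor locally uniform convergence.

We follow the strategy of \cite{DHM}. Time is cut into layers, and at the end of each layer only the correlation errors, in the sense of \cite{PS}, are expanded further. Two devices of Section \ref{sRec} are variants of devices in \cite{OAI}: a single energy bound for all the layers, and an exposure of the parameters in causal order, with the unexposed branches hidden. The virial argument of Lemma \ref{lBV} goes back to \cite{Ill,Den}.

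Our contribution is the treatment of the wall, which raises three difficulties.
\begin{itemize}
\item Degenerate configurations can no longer be estimated by translating clusters. We remove particles at a high rate in such configurations, and show at the end that, with high probability, no removal ever occurs.
\item Next to the wall, a collision may be followed at once by a second one. We show that the resulting velocities still have densities.
\item A curved wall may focus a whole beam on one point. We prove a shooting lemma that uses only the motion of the target.
\end{itemize}

\section{From the particles to a hierarchy with removals}

We set $\kappa=10^{-3}$, $b=\beta/8$ and $M(z)=\langle x\rangle^{-d-1}e^{-b|v|^2}$, where $z=(x,v)$. The diameter $\eps$ is always small enough. The letter $C$ denotes constants and $P$ denotes fixed powers of $|\log\eps|$; both may change from line to line. The hard sphere flow is defined almost everywhere and preserves the Lebesgue measure \cite{Al,CIP,Sim}.

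We write $Y(x,sv)$ for the position at time $s$ of the one-particle trajectory issued from $(x,v)$. The states that are regular on $[0,T]$ form an open set. On it, $Y$ is locally Lipschitz, and it is $C^1$ in the velocity where its value lies in $\Omega$. If $\Omega$ is unbounded, compactness is understood modulo translations, since a trajectory starting far away sees a flat wall or none.

\subsection{The removal of degenerate particles}

\begin{defin}[Stalled particles, companions]
Let $r=\eps^{1-2\kappa}$. A particle is \emph{stalled} if $|v|\le\eps^{0.68}$, or if $|v|\le\eps^{0.49}$ and $\operatorname{dist}(x,\partial\Omega)\le\eps^{0.9}$. Two particles are \emph{companions} if
\begin{itemize}
\item either $|x-x_*|\le r$ and $|v-v_*|\le\eps^{1/2-2\kappa}$,
\item or $|x-x_*|\le\eps^{0.598}$, $|v-v_*|\le\eps^{0.298}$ and $\min(|v|,|v_*|)\le\eps^{0.49}$.
\end{itemize}
The indicators of these conditions are $\chi_1(z)$ and $\chi_2(z,z_*)$. Two particles are \emph{in contact} if they are companions or at distance at most $\eps$.
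\end{defin}

Put $\lambda=\eps^{-\kappa}$. Computing the volumes of these sets gives, for $d=2,3$,
\begin{equation}\label{rare}
\lambda N\int\chi_1M+\lambda N^2\iint\chi_2\,M\otimes M\le C\eps^{0.03}.
\end{equation}

Attach independent Poisson clocks of rate $\lambda$ to each particle and to each ordered pair. Particle $i$ is \emph{removed} if its clock rings while it is stalled, or if the clock $(i,j)$ rings while $j$ is its companion. Until the last paragraph of Section \ref{sEnd} we work with this modified system. Its correlation functions $F_k(t)$ are defined by
$$N^k\int\varphi F_k(t)=\mathbb E\sum\varphi(z_{i_1}(t),\dots,z_{i_k}(t)),$$
where the sum runs over the $k$-tuples of distinct surviving particles. We set $F_0=1$.

\subsection{Pseudo-trajectories and the Duhamel formula}

A \emph{pseudo-trajectory} starts at time $t$ from $k$ particles, the \emph{roots}, and follows the hard sphere flow backwards to time $s$. At times $t_1>\dots>t_n$ an \emph{adjunction} is performed: a \emph{parent} $(x,v)$ is chosen among the particles present, and an \emph{offspring} with velocity $v_*$ is added. The adjunction carries a \emph{mark} of one of two kinds.
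\begin{itemize}
\item A collision mark $(v_*,\omega)$ puts the offspring at $x+\eps\omega$. Its weight is $\omega\cdot(v_*-v)\dd v_*\dd\omega$. The pair collides at once if this weight is positive.
\item A removal mark $(v_*,\xi)$ puts it at $x+\xi$. Its weight is $-\lambda N\chi_2\dd v_*\dd\xi$.
\end{itemize}
Only admissible choices are kept: the centres lie in $\overline\Omega$ and the spheres do not overlap. Let $Q_{k,n}G$ be the integral, over the times, parents and marks, of the product of three terms: the weights, the value of $G$ at the final configuration, and the survival factor
$$\exp\Big(-\lambda\int_s^t\Big[\sum_i\chi_1(z_i)+\sum_{i\ne j}\chi_2(z_i,z_j)\Big]\Big).$$
We write $|Q_{k,n}|$ when the weights are replaced by their absolute values.

We also need the forward version of this construction. Let $I\subset J$ be sets of particles present at time $s$, with $I$ ordered. A \emph{history} on $J$ with roots $I$ is an evolution of $J$ alone on $[s,t]$ in which nobody is removed, and each $j\in J\setminus I$ is discarded at an \emph{encounter} with a particle $i$ still present. The encounter is either a collision, at which $i$ is deflected (sign $+$) or not (sign $-$), or a ring of the clock $(i,j)$ between companions, at which $i$ is spared (sign $-$). All other collisions are performed as usual. For $|\varphi|\le1$, let $D(J)$ be the sum over these histories of the product of the signs times $\varphi(z_I(t))$.

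\begin{lemma}[Duhamel formula]\label{lDuh}
Almost surely,
\begin{equation}\label{path}
\varphi(z_I(t))\mathbf 1_{\{I\text{ survives}\}}=\sum_{J\supset I}D(J),\qquad |D(J)|\le2^{|J\setminus I|}.
\end{equation}
Moreover $F_k(t)=\sum_nQ_{k,n}F_{k+n}(s)$, and $\|Q_{k,n}G\|_{L^1}\le(2N)^n\|G\|_{L^1}$ for symmetric $G$. The expected number of histories with $k$ roots and $n$ discards is $N^k\int|Q_{k,n}|F_{k+n}(s)$.
\end{lemma}

\begin{proof}
For $\sigma\in[s,t]$, form the sum of the $D(J)$ computed on $[\sigma,t]$ from the true states at time $\sigma$. It can change only at an encounter. When $i$ and $j$ meet, the histories on $J\ni i,j$ that discard $j$ at that instant are lost. Their signed sum equals the jump of the term $J\setminus\{j\}$ caused by the deflection or removal of $i$. So the sum is constant, and its value at $\sigma=t$ is the left side of \eqref{path}. This identity holds in every subsystem containing $I$, and M\"obius inversion gives the bound on $D(J)$.

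Now take expectations, and use as variables the final states of the roots and the parameters of the discards. A discard at a collision has Jacobian $\eps^{d-1}|\omega\cdot(v_*-v)|$, as in \cite{Spo,Sim}. Averaging over the clocks gives $\lambda\chi_2$ for each other discard, and the survival factor. Hence
$$\int\varphi\,Q_{k,n}G=\frac{N^n}{n!}\int\mathbb E[D]\,G,$$
the last integral being over the admissible configurations of $k+n$ particles. The same identity without signs counts the histories. All the claims follow.
\end{proof}

\section{The geometrical lemmas}

In this section velocities are reversed, so that pseudo-trajectories run forwards. The time elapsed is called the \emph{age}.

\subsection{The regularity of the trajectories}

\begin{lemma}[Bounded variation of the velocities]\label{lBV}
Consider $m\le P$ hard spheres with $\sum|v_i|^2\le R^2$. On a time interval of length $T$, the total variation of their velocities is at most $Cm^2(1+R)^2$.
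\end{lemma}

\begin{proof}
Let $V_c$ and $V_w$ be the sums of the $|\Delta v_i|$ over the collisions and over the reflections. Let $\mathsf n$ be a bounded Lipschitz field equal to the inward normal on the wall. The quantity $\sum v_i\cdot\mathsf n(x_i)$ increases by $|\Delta v_i|$ at a reflection and changes by $O(\eps|\Delta v_i|)$ at a collision. Its derivative is otherwise $O(R^2)$. Thus $V_w\le C(mR+R^2+\eps V_c)$.

Next consider
$$\sum_{i<j}\frac{x_i-x_j}{|x_i-x_j|}\cdot(v_i-v_j).$$
It does not decrease in free flight, and it loses at most $m|\Delta v_i|$ at a reflection. At a collision of $i$ and $j$, the term $(i,j)$ gains $2|\Delta v_i|$. For each third particle $l$, the sum of the terms $(i,l)$ and $(j,l)$ does not decrease. Indeed $\Delta v_i=-\Delta v_j$ is a positive multiple of $x_i-x_j$, and $x/|x|$ is a monotone field. So $V_c\le2m^2R+mV_w$. We conclude since $m\eps$ is small.
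\end{proof}

\begin{defin}[Mobile curves]
Let $\gamma$ be a curve defined on an interval. A time $s$ is \emph{straight} if $|\dot\gamma(s)|\ge\eps^{0.68}$ and
$$|\dot\gamma(s')-\dot\gamma(s)|\le\tfrac14\eps^\kappa|\dot\gamma(s)|$$
for all $s'$ in the interval with $|s'-s|\le\eps^{0.99}/|\dot\gamma(s)|$. The curve is \emph{mobile} if its speed and the variation of $\dot\gamma$ are at most $P$, and the times that are not straight have measure at most $\eps^{\kappa/4}$.
\end{defin}

A restriction of a mobile curve is mobile.

\begin{lemma}[Separation]\label{lSep}
Consider at most $P$ particles of total energy at most $P$, split into classes that follow the hard sphere flow independently. At no more than $P$ instants, particles may be added, dropped or reassigned.
\begin{itemize}
\item[(a)] Outside a set of times of measure $P\eps^\kappa$, any two particles at distance at most $\eps^{1-\kappa}$ are companions.
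\item[(b)] Suppose that, on some interval, a particle is stalled or has a companion in its class for a total time at most $\eps^{\kappa/2}$. Then its trajectory is mobile on that interval.
\end{itemize}
\end{lemma}

\begin{proof}
Discard the times within $\eps^{0.3}$ of the special instants. Let $y$ be a position or a difference of two positions, and let $\Delta\in\{\eps^{1/2},\eps^{0.3}\}$. Cut time into windows of length $\Delta$. Discard a window if $\dot y$ has variation more than $\eps^{-2\kappa}\Delta/4$ on the union of it and its two neighbours. By Lemma \ref{lBV} this removes measure at most $P\eps^{2\kappa}$.

Suppose that $|\dot y|>\eps^{-2\kappa}\Delta$ somewhere in a remaining window. Then, on the three windows, $y$ moves in a fixed direction with speed at least $\frac34\eps^{-2\kappa}\Delta$. The times when $|y|\le\eps^{1-\kappa}$ therefore lie in an interval of length $3\eps^\kappa\Delta$, and we discard its $\eps^\kappa\Delta$-neighbourhood. In all, we have discarded measure at most $P\eps^\kappa$. At every remaining time $t$, if $|y(s)|\le\eps^{1-\kappa}$ for some $s$ with $|s-t|\le\eps^\kappa\Delta$, then
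\begin{equation}\label{sep}
|\dot y(t)|\le\eps^{-2\kappa}\Delta,\qquad|y(t)|\le\eps^{-2\kappa}\Delta^2 .
\end{equation}
With $\Delta=\eps^{1/2}$ this gives (a).

For (b), take a remaining time at which the particle is not stalled and has no companion in its class. If its speed exceeds $\eps^{0.49}$, the bound on the variation for $\Delta=\eps^{1/2}$ shows that the time is straight. Otherwise, \eqref{sep} with $\Delta=\eps^{0.3}$ excludes any collision within a time $\eps^{0.301}$. This exceeds $\eps^{0.99}/|v|$, and the wall is farther than $\eps^{0.9}$. So the time is again straight.
\end{proof}

\subsection{A shooting lemma that allows focusing}

\begin{lemma}[Shooting at a mobile target]\label{lShoot}
Let $\cK$ be a compact set of states regular on $[0,T]$, and let $\gamma$ be mobile on a subinterval of $[0,T]$. Let $\eps\le\rho\le2r$ and $\sigma\ge\rho$. For every $x$,
$$\big|\{v:\ (x,v)\in\cK,\ |Y(x,sv)-\gamma(s)|\le\rho\text{ for some }s\ge\sigma\}\big|\le P\big(\rho/\sigma+\eps^{\kappa/4}\big).$$
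\end{lemma}

\begin{proof}
After a hit, the distance stays below $3\rho$ for a time $\rho/P$. We extend $\gamma$ by a constant for that long and count the added times as not straight. The measure is then at most $P\rho^{-1}\int_\sigma m(s)\dd s$, where $m(s)$ is the measure of the $v$ with $(x,v)\in\cK$ and $|Y(x,sv)-\gamma(s)|\le3\rho$.

\emph{Short flights.} Before a small age $\sigma_0=\sigma_0(\cK)$ there is at most one reflection. If it occurs at age $s_1(v)$ with normal $e(v)$, then
$$Y(x,sv)=x+sv-2(s-s_1)(v\cdot e)e.$$
By transversality, $|\nabla s_1|+|\nabla e|\le Cs_1$. The derivative of this expression in $v$ is therefore $s\cS+O(s^2)$, with $\cS$ a fixed orthogonal symmetry. Covering the velocities by a bounded number of small balls gives $m(s)\le C(\rho/s)^d$. These ages contribute at most $P\rho/\sigma$.

\emph{Long flights.} Let $s\ge\sigma_0$. The path issued from $x$ in a direction $\theta$ has a bounded number of segments. The speeds for which the particle is within $3\rho$ of a given point at age $s$ thus have measure at most $C\rho$. It remains to bound by $C\eps^{\kappa/4}$ the measure of the pairs $(s,\theta)$ such that a segment of the path passes within $3\rho$ of $\gamma(s)$. We may assume that $s$ is straight.

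Suppose first that the segment makes an angle less than $\eps^\kappa$ with $\pm\dot\gamma(s)$. For fixed $s$, its line is then within $C\eps^\kappa$ of a given line. A transversal reflection is a local $C^1$ diffeomorphism of the space of oriented lines. By compactness, the directions are covered by a bounded number of patches on which $\theta$ is a Lipschitz function of that line. So these $\theta$ have measure at most $C\eps^\kappa$.

Otherwise, fix $\theta$ and the segment. On the interval of radius $\eps^{0.99}/|\dot\gamma(s)|$ around $s$, the target crosses the $3\rho$-neighbourhood of the line in a time at most $C\rho/(\eps^\kappa|\dot\gamma(s)|)$. This is a fraction at most $C\eps^{0.007}$ of the interval. Extracting a subcover of overlap two, these $s$ have measure at most $C\eps^{0.007}$.
\end{proof}

A fixed regular trajectory $\gamma$ is mobile for small $\eps$. Letting $\eps\to0$ and using (H), we obtain, for every $x$,
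\begin{equation}\label{null}
Y(x,sv)\ne\gamma(s)\quad\text{for all }s\in(0,T],\quad\text{for almost every }v.
\end{equation}

\subsection{Adjunctions next to the wall}

Give the collision marks the probability law proportional to $e^{-b|v_*|^2}\dd v_*\dd\omega$.

\begin{lemma}[Good marks]\label{lAdj}
Given $K_0,\eta>0$, there are $K$ and a compact set $\cK$ of states regular on $[0,T]$ with the following property. For every parent $(x,v)$ with $|v|\le K_0$, the admissible collision marks outside a set of probability at most $\eta$ are \emph{good}. This means that, when parent and offspring evolve alone:
\begin{itemize}
\item[(i)] They collide at most once at ages $0<s\le1/K$, and such a collision occurs before the age $K\eps$. The mark is called \emph{active} if they collide at some age in $[0,K\eps]$.
\item[(ii)] If the mark is active, their distance exceeds $\max(\eps,s/K)$ for $K\eps\le s\le T$.
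\item[(iii)] Let $(x',u)$ be the state of the offspring at its creation, or the state of either particle just after a collision in $[0,K\eps]$. Then $(x,u)$ and $(x',u)$ lie in $\cK$. The law of $u$, restricted to the good marks, has density at most $K$.
\end{itemize}
\end{lemma}

The proof is in Appendix \ref{aAdj}. We say that a good mark \emph{acts} on the offspring from age $0$. If it is active, it also acts on the parent, from the parent's first collision onwards.

\begin{corol}[Hitting a given target]\label{cHit}
Fix the parent and a mobile curve $\gamma$. Let a particle on which the mark acts move as in Lemma \ref{lAdj} up to the age $K\eps$, and freely afterwards. Consider the good marks for which it becomes a companion of $\gamma$, or comes within $2\eps$ of $\gamma$ at an age at least $\eps^{1-\kappa/2}$. They have probability at most $\eps^{\kappa/5}$.
\end{corol}

\begin{proof}
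The speed of the particle is bounded below, so only the first kind of companionship can occur. After the age $K\eps$ the particle stays within $C\eps$ of $Y(x,su)$, with $u$ as in (iii). Apply Lemma \ref{lShoot} with $(\rho,\sigma)=(C\eps,\eps^{1-\kappa/2})$ and with $(\rho,\sigma)=(2r,\eps^{1/2})$.

Only companionship before the age $\eps^{1/2}$ remains. The velocity is then within $C\eps^{1/2}$ of one of the $u$, or of its image by a fixed symmetry. The values of $\dot\gamma$ are covered by $P/w$ balls of radius $w=\eps^{1/2-2\kappa}$. This case therefore has probability at most $Pw^{d-1}$.
\end{proof}

\begin{lemma}[Generic pseudo-trajectories]\label{lGen}
Fix $n$, and roots whose trajectories are regular and do not meet. Consider the pseudo-trajectory with $\eps=0$, in which collisions occur only at the adjunctions. For almost all times and collision marks, its flights are regular and its adjunctions take place in $\Omega$. Two of its particles meet only at an adjunction, as parent and offspring.

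For such parameters, let $\eps\to0$, and let the roots and the end times converge. Then the pseudo-trajectory of diameter $\eps$ converges. For small $\eps$ it has no other collision, no stalled particle and no companions.
\end{lemma}

\begin{proof}
Argue by induction on the adjunctions. A regular trajectory is on the wall at finitely many times, and the new velocities have densities. So (H) and \eqref{null} show that the new flights are regular and miss the earlier ones. Two flights created by the same collision miss each other by Step 3 of Appendix \ref{aAdj}. The second part follows by continuity, since the relative velocity at an adjunction is not zero.
\end{proof}

\section{The centred expansion}

Fix an integer $L$, to be chosen later, and put $\tau=T/L$. For $t\le T$, set $T_\ell=\ell t/L$ and $f_\ell=f(T_\ell)$. All estimates are uniform in $t$. The correlation errors are defined by
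$$E^\ell_I=\sum_{H\subset I}(-f_\ell)^{\otimes(I\setminus H)}F_H(T_\ell),\qquad\text{so that}\qquad F_I(T_\ell)=\sum_{H\subset I}f_\ell^{\otimes(I\setminus H)}E^\ell_H .$$
We use the thresholds $\Lambda_L=\lceil|\log\eps|^3\rceil$ and $\Lambda_{\ell-1}=\Lambda_\ell^5$.

\subsection{The initial data and the approximation on one layer}

\begin{lemma}[Initial correlations]\label{lIni}
For $k\le P$, one has $|E^0_k|\le C^k\eps^{j/7}f_0^{\otimes k}$. Here $j$ is the number of \emph{isolated} arguments, those at distance more than $2\eps$ from all the others.
\end{lemma}

The proof is in Appendix \ref{aIni}. On the layer $[T_{\ell-1},T_\ell]$, put
$$g_{\ell,n}=Q_{1,n}f_{\ell-1}^{\otimes(n+1)},\qquad g_\ell=\sum_ng_{\ell,n},\qquad h_\ell=g_\ell-f_\ell.$$
The \emph{reference measure} on marks is $e^{-b|v_*|^2}\dd v_*\dd\omega$ for collision marks. For removal marks it is $\lambda Ne^{-b|v_*|^2}\dd v_*\dd\xi$, restricted to
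$$\{|\xi|\le r\}\cup\{|\xi|\le\eps^{0.598},\ |v_*|\le2\eps^{0.298}\}.$$
This set contains all removal marks of nonzero weight, and its mass is at most $\eps^{1/2}$.

\begin{lemma}[One layer]\label{lOne}
If $\tau$ is small enough, depending on $A$ and $\beta$, then
$$\sum_n2^n|g_{\ell,n}|\le C\langle x\rangle^{-d-1}e^{-4b|v|^2},$$
with $C$ independent of $L$. Let $\mathcal R$ be the set of $(s,z)$ such that the backward trajectory of $z$ is regular for a time $s$. For a suitable version of $f$, one has $h_\ell(z)\to0$ uniformly for $(T_\ell,z)$ in compact subsets of $\mathcal R$.
\end{lemma}

\begin{proof}
The bound is Lanford's estimate \cite{Lan,GST}, to which the removal marks add a vanishing mass. The root moves by at most $\tau$ times the square root of the total energy, which transfers the spatial weight.

The same estimate allows us to iterate the mild form of \eqref{Boltz} on any interval of length at most $\tau$. This expresses $f$ almost everywhere as the corresponding series with $\eps=0$. By Lemma \ref{lGen} and dominated convergence, that series is continuous on $\mathcal R$ if its datum is. By induction in time, $f$ has a version that is continuous on $\mathcal R$ and satisfies the series identity everywhere on $\mathcal R$. The same two arguments give $h_\ell(z)\to0$ along every sequence $(T_\ell,z)$ converging in $\mathcal R$. For large $|x|$ we use the spatial decay.
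\end{proof}

\subsection{Cancellations and diagrams}

In the definition of $E^\ell_I$, write $-f_\ell=-g_\ell+h_\ell$. Expand $g_\ell$ and $F_H(T_\ell)$ down to time $T_{\ell-1}$, and express $F(T_{\ell-1})$ through $E^{\ell-1}$.

In each resulting term, a root is \emph{real} (it belongs to $H$), a \emph{ghost} (it carries $-g_\ell$) or a \emph{defect} (it carries $h_\ell$ and ends there). The real roots generate one pseudo-trajectory, and each ghost root generates its own. These are the \emph{classes}; different classes ignore each other. The \emph{tree} of a real or ghost root consists of the root and its descendants by adjunction within the layer. At time $T_{\ell-1}$, a particle either \emph{stops}, with the factor $f_{\ell-1}$, or is \emph{passed on} as an argument of $E^{\ell-1}$. Only particles of the real class can be passed on.

Let $\mathcal T_\ell E^{\ell-1}$ be the sum of the terms with at most $\Lambda_\ell^2$ adjunctions in all. The operator $\mathcal T_\ell$ is linear.

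\begin{lemma}[Cancellation]\label{lCan}
In $\mathcal T_\ell$ one may keep only the terms in which every tree that passes on nothing has a contact with another tree.
\end{lemma}

\begin{proof}
Ordering the adjunction times identifies the parameters of a pseudo-trajectory with those of its trees. So real and ghost roots are integrated over the same parameters. Call a root free if its tree passes on nothing and has no contact with another tree. Switch the free root of smallest label between real and ghost. This preserves admissibility, all trajectories, the product of the survival factors and the set of free roots. It reverses the sign.
\end{proof}

Put $\widetilde E^\ell=\mathcal T_\ell\cdots\mathcal T_1E^0$, and define $\widetilde F^\ell$ from $\widetilde E^\ell$ as $F(T_\ell)$ is defined from $E^\ell$.

\begin{defin}[Diagrams]
A \emph{diagram} is a stack of terms kept in Lemma \ref{lCan}, one for each layer from some $T_\ell$ down to $0$. The particles passed on by a layer are the roots of the next one. We also allow the top layer to be \emph{open}: its roots are all real, and no contact or bound on the number of adjunctions is imposed in it.

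The \emph{terminal roots} are the defects, the arguments of $E^0$, and the roots of non-open layers whose trees pass on nothing.

Let $\Theta$ be the total time during which at least two particles are present and some particle is stalled or has a companion in its class. The \emph{weight} of the diagram is the absolute value of the product of the adjunction weights, the factors $f_\ell$, $h_\ell$ and $E^0$, and $e^{-\lambda\Theta}$.
\end{defin}

Let $W_{k,n}$ be the total weight of the diagrams with $k$ top roots and $n$ adjunctions, as a function of the top roots. The product of the survival factors is at most $e^{-\lambda\Theta}$. So diagrams bound $|\widetilde E^\ell_k|$, and open diagrams bound $|Q_{k,n}||\widetilde F^{\ell-1}_{k+n}|$.

\section{The control of the recollisions}\label{sRec}

\subsection{The total weight of the diagrams}

\begin{propo}[Summability of the diagrams]\label{pSum}
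There is an integer $L$ such that, for $k\ge1$ and $k+n\le P$, and for small $\eps$,
$$W_{k,n}\le(Ck)^{Ck}\,4^{-n}M^{\otimes k}.$$
\end{propo}

\begin{proof}
Fix the number $k^*$ of terminal roots. Let $\cE$ be the sum of the squared velocities of the top roots and of the $n$ marks. It equals the sum of the squared final velocities of all the particles. Each top root moves by at most $T\sqrt\cE$. By Lemmas \ref{lIni} and \ref{lOne}, the product of the final factors is therefore at most
$$(Ck)^{Ck}C_0^n\,M^{\otimes k}\;\Pi\,e^{-2b\cE}\prod_{j=1}^ne^{-b|v_{*j}|^2}.$$
Here $C_0$ does not depend on $L$. The factor $\Pi\le1$ is a product over the terminal roots other than the top roots. It contains $\eps^{1/7}$ for each isolated argument of $E^0$, and $|h_\ell|e^{4b|v|^2}/C$ for each defect.

The roots of a layer lead to distinct terminal roots, so a non-open layer has at most $k^*$ roots. The choices among stop, real, ghost and defect at all the levels, and among stop and argument at time $0$, thus form a four-letter word of length at most $2k+n+Lk^*$.

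Let $\nu$ be the product of the counting measure on words and parents, the Lebesgue measure on ordered times, and the reference measures on marks. Put $B_j=1+|v_{*j}|+|v_{\rm parent}|$. By the Cauchy--Schwarz inequality, the remaining integral is at most $(\mathcal I_1\mathcal I_2)^{1/2}$, where
$$\mathcal I_1=\int\Pi^2e^{-2\lambda\Theta}e^{-2b\cE}\dd\nu,\qquad\mathcal I_2=\int\prod_jB_j^2\,e^{-2b\cE}\dd\nu .$$

A layer with $k'$ roots and $n'$ adjunctions has mass at most
$$\frac{(C\tau(k'+n'))^{n'}}{n'!}\le e^{k'}(Ce\tau)^{n'}.$$
The $n$ adjunctions can be shared among the layers in at most $2^{n+L}$ ways. For $\mathcal I_2$, the sum of $B_j^2$ over the parents is at most $3(1+|v_{*j}|^2)(k+n+\cE)$. The ordered times have volume at most $T^n/n!$, and $(k+n+\cE)^ne^{-2b\cE}\le C^{k+n}n!$. Hence
$$\mathcal I_1\le C_L^{k+k^*}(C\tau)^n,\qquad\mathcal I_2\le C_L^{k+k^*}(CT)^n,$$
with $C$ independent of $L$, and $C_L\ge2$.

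Choose $L$ so large that Lemma \ref{lOne} applies and $C_0C\sqrt{\tau T}\le1/16$. Define $\vartheta>0$ by $C_L^\vartheta=2$. The values $k^*\le2k+\vartheta n$ satisfy the required bound.

For the other values we have $n>k$, because $k^*\le k+n$. Then $\mathcal I_2\le C^n$, with $C$ now depending on $L$. Proposition \ref{pRec} below, with $\delta$ small enough, concludes.
\end{proof}

\subsection{Diagrams with many terminal roots}

\begin{propo}[Control of the recollisions]\label{pRec}
Fix $L$ and $\vartheta,\delta>0$. Let $k\le n\le P$ and let $\eps$ be small. The diagrams with at least $\vartheta n$ terminal roots other than the top roots contribute at most $\delta^n$ to $\mathcal I_1$, uniformly in the top roots.
\end{propo}

\begin{proof}
Let $\mathbb P$ be the law under which the following are independent: a uniform word, $n$ ordered uniform times in $[0,T]$, uniform parents in $\{1,\dots,k+n\}$, and marks with the normalised reference law. Choices that define no diagram are ignored. Then $\nu\le C^n\mathbb P$.

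Call a contribution \emph{negligible} if it can be made less than $\delta^n$ for any prescribed $\delta$. To do so we choose $K_1$, $\alpha$, $K_0$, $\eta$ and $\eps$, in that order. The words ``before'' and ``last'' refer to the backward reading of the diagram. Because of the exponential factors in $\mathcal I_1$, we may assume that
$$\cE\le K_1n,\qquad\Theta\le\eps^{\kappa/2}.$$

\paragraph{Step 1: most adjunctions are good.}
Call an adjunction \emph{good} if:
\begin{itemize}
\item[(G1)] its parent has speed at most $K_0$, and its mark is good in the sense of Lemma \ref{lAdj};
\item[(G2)] its time is at distance at least $\eps^{1/2}$ from the other adjunction times and from the $T_\ell$;
\item[(G3)] at that time, every particle within $\eps^{1-\kappa}$ of the parent is its companion, and the parent has no companion in its own class.
\end{itemize}

At most $K_1n/K_0^2$ particles are faster than $K_0$ at any time. Given the times and the earlier choices, (G1) thus fails with probability at most $K_1/K_0^2+2\eta$. The probability of $\alpha n$ such failures is at most $2^n(K_1/K_0^2+2\eta)^{\alpha n}$, which is negligible.

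For (G2) and (G3), charge a pair of close times to the second one. Given the earlier adjunctions, a failure forces $t_j$ into a set of measure at most $P\eps^{\kappa/2}$. This follows from Lemma \ref{lSep}(a), applied to the diagram continued without further adjunctions, and from the bound on the part of $\Theta$ already accumulated. So $\alpha n$ failures have probability at most $2^nn!\,(P\eps^{\kappa/2})^{\alpha n/2}$. This is negligible since $n\le P$.

We may assume that at most $2\alpha n$ adjunctions are not good. After a good adjunction, parent and offspring meet no third particle of their class for a time $\eps^{1-\kappa/2}$.

\paragraph{Step 2: chains and events.}
An adjunction \emph{acts} on its offspring. It also acts on its parent if the pair collides at once, or if the adjunction is good and active; the action then starts at their first collision. A \emph{recollision} is any collision other than one at the instant of an adjunction, or the one allowed by Lemma \ref{lAdj}(i) after a good adjunction.

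The \emph{predecessor} of an adjunction is the last earlier adjunction that acted on its parent. The \emph{chain} of a particle at a given time consists of the last adjunction that acted on it and all the iterated predecessors of that adjunction. It contains every adjunction that has acted on the particle, and the creations of all its ancestors.

Let $\cK'\subset\mathcal R$ be the compact set of pairs $(s,z)$ reached by free backward flight from a state of $\cK$, with velocity reversed, at a time at most $T$. An isolated argument of $E^0$ contributes $o(1)$ to $\Pi$. By Lemma \ref{lOne}, so does a defect lying in $\cK'$. If there are $\vartheta n/2$ such roots, the contribution is negligible.

Otherwise, at least $\vartheta n/2$ terminal roots are not of these two kinds and are not top roots. To each of them we assign a \emph{witness}:
\begin{itemize}
\item for a real or ghost root, a contact between its tree and another tree, chosen so that as few adjunctions as possible have been performed;
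\item for an argument of $E^0$, its being within $2\eps$ of another argument at time $0$;
\item for a defect, its arrival outside $\cK'$.
\end{itemize}

The \emph{events} are the witnesses and all the recollisions. Read them in order, recollisions first in case of a tie. At each event, \emph{expose} the chains of the one or two particles involved. The creation of every root with a witness gets exposed. So the number $n'$ of exposed adjunctions is at least $\vartheta n/2$. Let $q$ be the number of events that expose something new.

\paragraph{Step 3: few events.}
Suppose that $q\le3\alpha n$. The exposed set is a disjoint union of $m\le6\alpha n$ paths for the predecessor relation. There are at most $4^n$ choices for this set and for the first elements of the paths.

Every other exposed adjunction must be assigned to one of the $m$ paths. Its parent must then be one of the two particles of the preceding element of that path, which has probability at most $2/n$. For small $\alpha$, the total probability is thus at most
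$$4^n\max_{n',m}\,(2m/n)^{n'-m}\le4^n(12\alpha)^{\vartheta n/4}.$$
This is negligible.

\paragraph{Step 4: many events.}
Suppose that $q>3\alpha n$. For each of the $q$ events, \emph{designate} the last of the adjunctions it newly exposes. At least $\alpha n$ designated adjunctions are good.

Let $j$ be one of them. It is the last adjunction to have acted on some particle $p$ of its event. The particle $p$ has had no recollision since then, or $j$ would have been exposed earlier. So $p$ moves as in Corollary \ref{cHit} until the event. In particular the event is not the witness of a defect, and it involves a second particle $p'$.

\emph{The chain of $p'$ does not contain $j$.} Otherwise that chain would be new from $j$ onwards, so $j$ would also be the last adjunction to have acted on $p'$. The two particles would then move as the active pair of Lemma \ref{lAdj}, and (i) and (ii) exclude a recollision. A witness could only occur when they are in different trees, or at time $0$. By (G2) this is at an age at least $\eps^{1/2}$, where (ii) and (iii) exclude it.

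\emph{The event is one of those considered in Corollary \ref{cHit}.} Otherwise $p$ and $p'$ come within $2\eps$ at an age less than $\eps^{1-\kappa/2}$. By (G2) and Lemma \ref{lAdj}(i), $p'$ was present at time $t_j$ and is not the parent or offspring of $j$. It was within $\eps^{1-\kappa}$ of the parent, so by (G3) it was a companion of the parent, in another class. The event is therefore not a recollision. It is not a witness either, because the same two trees had a contact before the adjunction $j$ was performed.

\emph{The target does not depend on the mark of $j$.} Fix the word, all times and all parents. Fix also, for each adjunction, whether it is good, whether it is active, and whether the pair collides at once. Let $X$ be the set exposed up to and including the event, with $j$ omitted. It is closed under predecessors.

Define a reduced diagram by performing only the adjunctions of $X$. If an adjunction outside $X$ acts on its parent, drop that parent. Do so at the time of the adjunction if the pair collides at once, and at the age $K\eps$ otherwise; in the second case the parent meets nobody in between.

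Every earlier recollision involves two particles whose chains lie in $X$. So, until the event, each particle whose chain lies in $X$ has the same trajectory in the reduced and in the true diagram. The state of the parent of $j$ at time $t_j$, and the trajectory of $p'$, are thus functions of the marks in $X$.

By Lemma \ref{lSep}(b), the trajectory of $p'$ is mobile on the interval from $t_j$ (or from the creation of $p'$) to the event. Apply Corollary \ref{cHit} to the mobile initial portions of the reduced trajectory of $p'$, which form an increasing family. It confines the mark of $j$ to a set of probability at most $\eps^{\kappa/5}$, determined by the marks in $X$.

The sets $X$ are nested, and each contains the adjunctions designated earlier. There are at most $(Cn)^{Cn}$ choices for these sets, the designated adjunctions, their targets and the flags fixed above. For each choice, integrate the designated marks in reverse order. The total probability is at most $(Cn)^{Cn}\eps^{\kappa\alpha n/5}$. This is negligible since $n\le P$.
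\end{proof}

\section{The proof of the main result}\label{sEnd}

\subsection{The cut-off in the number of adjunctions}

\begin{lemma}[Truncation error]\label{lCut}
For $0\le\ell\le L$ and $k\le\Lambda_\ell$, one has $\|E_k^\ell-\widetilde E_k^\ell\|_{L^1}\le e^{-\Lambda_\ell}$.
\end{lemma}

\begin{proof}
The case $\ell=0$ is trivial. Assume the result for $\ell-1$ and write $\Lambda=\Lambda_\ell$. Then
\begin{equation}\label{ind}
\|F_m(T_{\ell-1})-\widetilde F_m^{\ell-1}\|_{L^1}\le C^me^{-\Lambda^5},\qquad m\le\Lambda^5 .
\end{equation}

Consider the sets $J$ with $k\le\Lambda$ given roots and $n\le\Lambda^4$ other particles. Count each of them with the smaller of $2^n$ and its number of histories in the layer. In the expectation of this count, replace $F$ by $\widetilde F$. Bound the main term by the number of histories and Proposition \ref{pSum}. Bound the error by $2^n$ and \eqref{ind}. After summing over the roots and dividing by $N^k$, the expectation is at most
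\begin{equation}\label{count}
(Ck)^{Ck}4^{-n}+(CN)^{k+n}e^{-\Lambda^5}\le(Ck)^{Ck}4^{-n}.
\end{equation}

Let $\mathcal B$ be the event that there is a history, starting at $T_{\ell-1}$ and ending by $T_\ell$, with one root and between $\Lambda^3$ and $2\Lambda^3$ discards. Extend its root alone up to $T_\ell$, ignoring its clock. This does not change $\Theta$, so \eqref{count} applies and gives $\mathbb P(\mathcal B)\le2^{-\Lambda^3}$.

Outside $\mathcal B$ there is no history with at most $\Lambda$ roots and at least $\Lambda^4$ discards. Indeed, in a history, define the past of a particle as the set of particles linked to it by a time-ordered sequence of encounters. The pasts of the roots finally cover all the particles. So some past exceeds $\Lambda^3$ particles, and when this first happens it has at most $2\Lambda^3$. Discarding each of its particles at its last encounter relevant to that past produces a history as in $\mathcal B$.

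Now truncate \eqref{path} at an order $j\le\Lambda^2$. Outside $\mathcal B$, bound the omitted terms by \eqref{count}. On $\mathcal B$, the normalised error is at most $(CN)^{\Lambda^2}$. Taking the supremum over $\varphi$,
$$\Big\|F_k(T_\ell)-\sum_{n\le j}Q_{k,n}F_{k+n}(T_{\ell-1})\Big\|_{L^1}\le(C\Lambda)^{C\Lambda}2^{-j}.$$
This also holds for $j<0$, because $\|F_k\|_{L^1}\le1$.

Apply it with $j$ equal to $\Lambda^2$ minus the number of ghost adjunctions, and sum using Lemma \ref{lOne}. We get
$$\|(E^\ell-\mathcal T_\ell E^{\ell-1})_k\|_{L^1}\le(C\Lambda)^{C\Lambda}2^{-\Lambda^2}.$$
Finally, Lemma \ref{lDuh} and the induction hypothesis give
$$\|(\mathcal T_\ell(E^{\ell-1}-\widetilde E^{\ell-1}))_k\|_{L^1}\le(CN)^{2\Lambda^2}e^{-\Lambda^5}.$$
The sum of these two bounds is less than $e^{-\Lambda}$.
\end{proof}

\subsection{The convergence of the marginals}

\begin{proof}[Proof of Theorem \ref{main}]
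Fix $k\ge1$ and a convergent sequence of times $t=t_\eps\le T$. We first show that $\|\widetilde E^L_k\|_{L^1}\to0$. By Proposition \ref{pSum} and dominated convergence, it suffices to treat a fixed number of adjunctions and almost every configuration of the roots. By (H) and \eqref{null}, we may assume that the trajectories of the roots are regular and do not meet.

Removal marks have vanishing mass. By Lemma \ref{lGen}, for almost all other parameters and small $\eps$, different trees have no contact. Every terminal root is then a defect converging to a point of $\mathcal R$, or an isolated argument of $E^0$. There is at least one terminal root, so the weight tends to zero by Lemmas \ref{lIni} and \ref{lOne}. Together with Lemma \ref{lCut}, this gives
$$\sup_{t\le T}\|F_k(t)-f(t)^{\otimes k}\|_{L^1}\to0 .$$

It remains to return to the true dynamics. By Proposition \ref{pSum} and Lemma \ref{lCut}, for $k=1,2$ and every $t\le T$, we have $F_k(t)\le CM^{\otimes k}$ up to an error of $L^1$ norm at most $Ce^{-|\log\eps|^3}$. The expected number of removals is
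$$\lambda\int_0^T\Big(N\int\chi_1F_1(t)+N^2\iint\chi_2F_2(t)\Big)\dd t,$$
and it tends to zero by \eqref{rare}. So the modified and the true systems coincide on $[0,T]$ with probability tending to one. The correlation functions of the true system are $\frac{N!}{(N-k)!\,N^k}f_N^{(k)}$, and the theorem follows.
\end{proof}

\appendix

\section{The proof of the lemma on good marks}\label{aAdj}

By compactness it suffices to consider a sequence along which $\eps\to0$, $(x,v)\to(x_0,v_0)$ and $\operatorname{dist}(x,\partial\Omega)/\eps\to y\in[0,\infty]$. We prove Lemma \ref{lAdj} near almost every mark, with $K$ and $\cK$ depending on that mark. Finitely many such neighbourhoods cover all but probability $\eta$.

Let $e$ be the inward normal at $x_0$, or any unit vector if $x_0\in\Omega$. ``Horizontal'' means orthogonal to $e$, and $\cS$ is the symmetry with respect to $e^\perp$.

\paragraph{Step 1: the flat model.}
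Dilate space and time by $1/\eps$. If $y=\infty$ the wall disappears, and only the collision at age $0$ is possible.

If $y<\infty$ the wall becomes a plane. Unfold the reflections, so that the parent $x_1$ collides either with the offspring $x_2$ or with its image. Put $\zeta_1=x_1-x_2$ and $\zeta_2=x_1-\cS x_2$. These vectors have the same horizontal part. A collision with $|\zeta_i|=1$ changes the derivative of the other vector by a nonnegative multiple of that horizontal part. So $|\zeta_1|^2$ and $|\zeta_2|^2$ are both convex in time.

For almost every mark, $|\zeta_1|$ therefore increases after age $0$, and there is at most one further collision. For that collision,
$$\zeta_2(0)=\cS\omega_1+2ye,\qquad\omega_1=-\omega.$$

\paragraph{Step 2: non-degeneracy.}
Suppose that there is at least one collision, and let $u_1,u_2$ be the velocities after the last one. We claim that, at almost every mark:
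\begin{itemize}
\item[(N)] $(u_1,u_2)$ is an immersion, each $u_i$ is a submersion, $\mathrm d|u_1|$ and $\mathrm d|u_2|$ are independent, and the horizontal parts of $u_1$ and $u_2$ differ.
\end{itemize}

Write $v_*=v_0+a\omega_1+w$, with $w\perp\omega_1$. A collision at age $0$ occurs when $a>0$, and it gives the velocities $v_0+a\omega_1$ and $v_0+w$. For these, (N) is immediate.

If the only collision is the later one, its normal $\omega_2$ is the projection of $\zeta_2(0)$ on the unit sphere along $v_0-\cS v_*$. So $(v_*,\omega_1)\mapsto(\cS v_*,\omega_2)$ is almost everywhere a local diffeomorphism, and we are back in the first case.

If there are two collisions, put $U=v_0+a\omega_1-\cS(v_0+w)$. Then $\omega_2$ is the first point of the unit sphere on the half-line $\zeta_2(0)+\R_+U$, and
$$u_1=v_0+a\omega_1-(U\cdot\omega_2)\omega_2,\qquad\cS u_2=\cS(v_0+w)+(U\cdot\omega_2)\omega_2 .$$
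For $y=0$ we have $\omega_2=\cS\omega_1$, and these functions are rational. For $y>0$ they are rational in the mark and in the square root of
$$(\zeta_2(0)\cdot U)^2-|U|^2(|\zeta_2(0)|^2-1).$$
This expression is not a square. Indeed, for generic $\omega_1$ it is a nondegenerate quadratic form in $U$, and $(a,w)\mapsto U$ is an affine isomorphism. So each condition in (N) fails either everywhere or on a null set. By homogeneity in $(v_0,a,w)$, if it fails everywhere for $v_0$, it fails everywhere for $v_0=0$.

Take $v_0=0$ and $\omega_1=-e+\psi+O(|\psi|^2)$, with $\psi$ horizontal. To first order in $(\psi,w)$, we find $\omega_2=e+(1+2y)\psi-2yw/a$ and
$$u_1=(2+2y)a\psi-2yw,\qquad\cS u_2=-ae+(1+2y)(w-a\psi).$$
This gives all of (N) at nearby points, except that $u_1$ is a submersion. For that, take $w=0$. The offspring is then at rest after the first collision, so $u_1\perp\omega_2$. To leading order in each component,
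$$u_1=a(2+2y)\big(\psi-(1+2y)|\psi|^2e\big).$$
The Jacobian of this map in $(a,\psi)$ is not zero for small $\psi\ne0$. This proves (N).

\paragraph{Step 3: the limit trajectories do not meet again.}
Write $Y=Y(x_0,\cdot)$. By (N) and (H), both trajectories $Y(su_i)$ are regular for almost every mark. We show that $Y(su_1)\ne Y(su_2)$ for all $s\in(0,T]$, for almost every mark. In the half-plane this holds because the horizontal velocities differ. So let $d=3$.

Call an age $s$ exceptional for $u$ if $Y(su)\in\partial\Omega$ or if $\mathrm dY(su)$ is singular. A regular $u$ has finitely many such ages. Indeed, on each segment the transversal Jacobi matrix is $A_1+sA_2$, with $A_1^TA_2$ symmetric and $\ker A_1\cap\ker A_2=\{0\}$. Then $A_1+iA_2$ is invertible, so $\det(A_1+sA_2)$ is a nonzero polynomial.

Locally, the marks with given $u_1$ form a surface, which $u_2$ immerses in $\R^3$. If a meeting occurs at an age that is not exceptional for $u_2$, then $u_2=s^{-1}Y^{-1}(Y(su_1))$ for a local inverse of $Y$. Such $u_2$ lie on countably many Lipschitz curves, which are null in the surface. By Fubini's theorem and symmetry, for almost every mark with a meeting, the meeting age is exceptional for both velocities.

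On each surface there are then finitely many possible ages and points of meeting. Almost every mark with a meeting is thus a density point, in its surface, of a set on which $Y(su_2)$ is constant for a fixed $s$. By the first variation formula, the differential of the length $s|u_2|$ is the component of $\mathrm dY$ along the final direction. (At the wall we use the branch of $Y$ before the reflection.) So $\mathrm d|u_2|$ vanishes on $\ker\mathrm du_1$. Likewise $\mathrm d|u_1|$ vanishes on $\ker\mathrm du_2$.

Both forms then vanish on $\ker\mathrm du_1\oplus\ker\mathrm du_2$. This subspace has dimension four in a space of dimension five, which contradicts their independence. So the marks with a meeting form a null set.

\paragraph{Step 4: back to the true wall.}
For almost every mark, the collisions and reflections of the flat model are transversal and occur in a definite order. The only exception is a parent with $y=0$ and $v_0$ horizontal which is not hit at age $0$. In that case $|\zeta_1|$ and $|\zeta_2|$ both increase strictly from age $0$, and the parent is never hit.

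The dilated wall converges locally in $C^2$. By the implicit function theorem, near such a mark the true pair has the same collisions at ages $O(\eps)$, and the velocities converge in $C^1$. With (N) and (H) this gives (iii).

After these collisions, the horizontal velocities differ. This also holds for almost every mark without a collision. Up to the age $s$, reflections change them by $O(s)$, since the normals are $e+O(s)$ and the total impulse is bounded by Lemma \ref{lBV}. So the particles separate linearly for $K\eps\le s\le1/K$. This gives (i), and also (ii) on that range. Step 3 and continuity give (ii) for $1/K\le s\le T$, after enlarging $K$. \qed

\section{The proof of the estimate on the initial correlations}\label{aIni}

Let $y_1,\dots,y_N$ be independent with the bounded density $\int f_0\dd v$. Let $\mathcal Z_m$ be the probability that $m$ of them do not overlap. Since $N\eps^d=\eps$, we have $\mathcal Z_{m+1}\ge\mathcal Z_m/2$ for $m<N$.

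Let $a_1,\dots,a_k$ be independent uniform labels in $\{1,\dots,N\}$. For $H\subset\{1,\dots,k\}$, let $\mathbf 1_H$ be the indicator of the following event: the labels $a_i$, $i\in H$, are distinct, and replacing each $y_{a_i}$, $i\in H$, by $x_i$ gives a configuration without overlap. Then $F_H(0)=f_0^{\otimes H}\mathcal Z_N^{-1}\mathbb E\mathbf 1_H$, so
$$E_k^0=f_0^{\otimes k}\,\mathcal Z_N^{-1}\,\mathbb E\sum_H(-1)^{k-|H|}\mathbf 1_H .$$

The sum is at most $2^k$ in absolute value. It vanishes if two unlabelled points overlap. Given the labels, the probability that they do not is at most $\mathcal Z_{N-k}\le2^k\mathcal Z_N$. Conditionally on that event, the labelled points remain independent of each other and of the rest, and any $m$ of the $y$ have joint density at most $C^m$.

The sum also vanishes unless each of the $j$ isolated indices $i$ has one of three properties:
\begin{enumerate}
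\item $a_i$ is repeated;
\item the ball $B(x_i,\eps)$ contains one of the $y$;
\item $a_i$ is not repeated, and $y_{a_i}$ is within $\eps$ of another $y$ or of some $x$.
\end{enumerate}
One of these properties is then shared by at least $j/3$ indices.

For the first, at least $j/6$ labels repeat an earlier one. This has probability at most $2^k(k/N)^{j/6}$. For the second, the balls are disjoint, so the probability is at most $2^k(C\eps)^{j/3}$. For the third, reveal the labelled points after the others, in increasing or in decreasing order. In one of the two orders, at least $j/6$ of them fall within $\eps$ of a point already known. This has probability at most $2^{k+1}(C\eps)^{j/6}$. Since $k\le P$, Lemma \ref{lIni} follows. \qed

\begin{thebibliography}{99}
\bibitem{Al} R. K. Alexander, \emph{The infinite hard sphere system}, Ph.D. thesis, University of California, Berkeley, 1975.
\bibitem{CIP} C. Cercignani, R. Illner and M. Pulvirenti, \emph{The mathematical theory of dilute gases}, Springer, 1994.
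\bibitem{DHM} Y. Deng, Z. Hani and X. Ma, \emph{Long time derivation of the Boltzmann equation from hard sphere dynamics}, arXiv:2408.07818.
\bibitem{DHM2} Y. Deng, Z. Hani and X. Ma, \emph{Hilbert's sixth problem: derivation of fluid equations via Boltzmann's kinetic theory}, arXiv:2503.01800.
\bibitem{DJW} Y. Deng, N. Jiang and Y. Wu, \emph{Long time derivation of the Boltzmann equation from dynamics of short-range potentials}, arXiv:2611.20208.
\bibitem{Den} R. Denlinger, \emph{Virial estimates for hard spheres}, arXiv:1605.00607.
\bibitem{Dol} T. Dolmaire, \emph{About Lanford's theorem in the half-space with specular reflection}, arXiv:2102.05513.
\bibitem{GST} I. Gallagher, L. Saint-Raymond and B. Texier, \emph{From Newton to Boltzmann: hard spheres and short-range potentials}, European Mathematical Society, 2014.
\bibitem{Guo} Y. Guo, \emph{Decay and continuity of Boltzmann equation in bounded domains}, arXiv:0801.1121.
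\bibitem{Hua} Z. Hua, \emph{A periodic long-time Boltzmann--Grad limit in every fixed dimension $d\ge4$}, arXiv:2609.29566.
\bibitem{Ill} R. Illner, \emph{On the number of collisions in a hard sphere particle system in all space}, Transport Theory Statist. Phys. 18 (1989).
\bibitem{KL} C. Kim and D. Lee, \emph{The Boltzmann equation with specular boundary condition in convex domains}, arXiv:1604.04342.
\bibitem{Lan} O. E. Lanford, \emph{Time evolution of large classical systems}, Lecture Notes in Physics 38, Springer, 1975.
\bibitem{LB} C. Le Bihan, \emph{Boltzmann--Grad limit of a hard sphere system in a box with isotropic boundary conditions}, arXiv:2104.04354.
\bibitem{OAI} OpenAI, \emph{The Boltzmann--Grad limit for stable radial potentials on regular kinetic intervals}, preprint, September 2026, github.com/openai/math.
\bibitem{PS} M. Pulvirenti and S. Simonella, \emph{The Boltzmann--Grad limit of a hard sphere system: analysis of the correlation error}, arXiv:1405.4676.
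\bibitem{Sim} S. Simonella, \emph{Evolution of correlation functions in the hard sphere dynamics}, arXiv:1205.2789.
\bibitem{Spo} H. Spohn, \emph{On the integrated form of the BBGKY hierarchy for hard spheres}, arXiv:math-ph/0605068.
\end{thebibliography}

\end{document}
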